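\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Lc{\mathcal{L}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Dc{\mathcal{D}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Rc{\mathcal{R}}
\newcommand\Tc{\mathcal{T}}
\newcommand\nn[1]{[\![#1]\!]}
\newcommand\dist{\mathrm{dist}}

\begin{document}

\begin{center}
{\bf\LARGE Interpolation and the Calabi--Yau problem for complete minimal hypersurfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\quad
Let $n\ge3$. We prove a Runge theorem with jet interpolation for complete minimal hypersurfaces of finite total curvature in $\R^{n+1}$. In particular, if $N$ is a closed stably parallelizable $n$-manifold and $\Lambda\subset N$ is finite, then every map $\Lambda\to\R^{n+1}$ extends to such a hypersurface $N\setminus E\to\R^{n+1}$ for some finite set $E$.

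The construction controls the directions of the ends. We use this to show that every convex domain in $\R^{n+1}$ contains a complete properly immersed minimal hypersurface through any given closed discrete subset. Hence complete bounded minimal hypersurfaces exist in every dimension, and Calabi's conjecture fails for immersed hypersurfaces in all dimensions.

\medskip
\noindent{\bf Keywords}\quad minimal hypersurface, finite total curvature, Runge approximation, interpolation, Calabi--Yau problem.

\medskip
\noindent{\bf MSC (2020)}\quad 53C42, 53A10, 35J93.
}
\end{quote}

\section{Introduction}

A complete minimal hypersurface $F\colon M^n\to\R^{n+1}$ has {\em finite total curvature} if its second fundamental form satisfies $\int_M|A|^n<\infty$. For $n\ge3$ it then has finitely many ends, each of which is a graph asymptotic to a hyperplane (Anderson \cite{An}, Schoen \cite{Sc}). If $M$ is orientable, capping off the ends gives a closed oriented immersed hypersurface. So $M$ is diffeomorphic to $N\setminus E$, where $N$ is closed and stably parallelizable and $E$ is finite. This is the counterpart of the Huber--Osserman description of minimal surfaces of finite total curvature.

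For surfaces the converse holds in a strong form. Alarc\'on, Castro-Infantes, and L\'opez \cite{ACL}, building on \cite{Lo}, showed that every finitely punctured compact Riemann surface carries a complete conformal minimal immersion of finite total curvature into $\R^3$ with prescribed values on a finite set. They also obtained Runge approximation and jet interpolation. These results now cover all codimensions and non-orientable surfaces \cite{AL22,AL26}. They depend on the Weierstrass representation, as does the rest of the approximation theory of minimal surfaces \cite{AFL}.

No such representation is available for $n\ge 3$. Examples with arbitrarily many ends were obtained by Fakhi and Pacard \cite{FP}, while much of the literature concerns rigidity and finiteness \cite{Sc,CG,DZ}. Our first result extends the theorem of \cite{ACL} to every dimension.

\begin{theorem}\label{th:interp}
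Let $N$ be a closed connected stably parallelizable manifold of dimension $n\ge3$ and let $\Lambda\subset N$ be finite. For every map $\Lambda\to\R^{n+1}$ there is a finite set $E\subset N\setminus\Lambda$ such that the map extends to a complete minimal immersion $N\setminus E\to\R^{n+1}$ of finite total curvature.
\end{theorem}

For example, every closed orientable $3$-manifold becomes a complete minimal hypersurface of finite total curvature in $\R^4$ after finitely many points are removed. Unlike in dimension two, $E$ cannot be prescribed, since at most two ends force a hyperplane or a catenoid \cite{Sc}. The same proof gives the following approximation theorem. A minimal immersion of a compact manifold with boundary is always assumed to extend minimally to a slightly larger manifold.

\begin{theorem}\label{th:runge}
Let $f\colon K\to\R^{n+1}$ be a minimal immersion of a compact oriented $n$-manifold with boundary, $n\ge 3$. Let $\Lambda\subset K$ be finite, $k\in\mathbb N$, and $\epsilon>0$. There are a connected $n$-manifold $M\supset K$ and a complete minimal immersion $F\colon M\to\R^{n+1}$ of finite total curvature such that $\|F-f\|_{C^k(K)}<\epsilon$, and $F$ and $f$ have the same $k$-jet at each point of $\Lambda$.
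\end{theorem}

A celebrated use of Runge's theorem in dimension two concerns Calabi's conjecture \cite{Ca} that a complete minimal hypersurface of a Euclidean space is unbounded. After the examples of Jorge and Xavier \cite{JX} in a slab, Nadirashvili \cite{Na} disproved it in $\R^3$. Mart\'in and Morales \cite{MM} found complete proper examples in convex domains, whereas Colding and Minicozzi \cite{CM} proved the conjecture for embedded surfaces of finite topology.

In higher dimensions, bounded complete minimal submanifolds of codimension at least two arise as products or as complex hypersurfaces \cite{Gl}. In codimension one, products with $\R^{n-2}$ are unbounded. Aryan and McWeeney \cite{AM} recently constructed complete embedded minimal hypersurfaces which are not proper. To our knowledge, no bounded complete minimal hypersurface was known for any $n\ge3$. Our second main result provides them in abundance.

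\begin{theorem}\label{th:CY}
Let $n\ge3$, let $\Dc\subset\R^{n+1}$ be a convex domain, and let $Z$ be a closed discrete subset of $\Dc$, possibly empty. There are a connected oriented $n$-manifold $M$ and a complete proper minimal immersion $F\colon M\to\Dc$ with $Z\subset F(M)$. Moreover, $F$ can be chosen to approximate in $C^k$ any given compact oriented minimal hypersurface with boundary in $\Dc$.

In particular, the unit ball of $\R^{n+1}$ contains complete minimal hypersurfaces.
\end{theorem}

For surfaces, hitting closed discrete sets goes back to \cite{AC}. Our hypersurfaces are immersed, and Theorem \ref{th:CY} does not control the topology of $M$. In particular, we do not decide whether a bounded example can be embedded or diffeomorphic to $\R^n$.

The method is as follows. We extend the given minimal piece to an arbitrary closed hypersurface $N$. We then cancel the mean curvature of $N$ on average by attaching a very large number of tiny catenoidal necks. On its other side, each neck opens into a catenoid of fixed size tangent to $N$. A catenoid has tangent hyperplanes in almost every direction, so its axis can be chosen almost freely. This is what allows us to make all ends nearly tangent to a convex hypersurface.

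Several ingredients have precedents. Gluing at a point of tangency appears in \cite{MPP,FP}. Arrays of small necks act as a source of mean curvature in the doubling construction of Kapouleas and Yang \cite{KY}, and in a linear setting in the homogenization of perforated domains \cite{CiM}. Once tangential extensions are available, completeness follows from Nadirashvili's Pythagorean argument, in a form close to that of \cite{AL16}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the linear tools. Section \ref{sec:interp} contains the gluing theorem and the proofs of Theorems \ref{th:interp} and \ref{th:runge}. Theorem \ref{th:CY} is proved in Section \ref{sec:CY}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge3$, manifolds are oriented, $k\ge2$ is an integer, and $\sigma=10^{-3}$. We use $\sigma$ both as a H\"older exponent and in the weights.

\subsection{The mean curvature operator}
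Let $X\colon M^n\to\R^{n+1}$ be an immersion with unit normal $\nu$. Put $H(X)=\langle\Delta X,\nu\rangle$ and $L_X=\Delta+|A|^2$. The derivative of $H$ at $X$ in the direction $V\colon M\to\R^{n+1}$ is
\[
\Lc_XV=L_X\langle V,\nu\rangle+dH(X)(V^\top).
\]
If $X$ is minimal, tangential fields do not contribute. For every $X$, we have $\Lc_X(\rho\circ X)=0$ when $\rho$ is a Killing field of $\R^{n+1}$.

We call $r\colon M\to(0,\infty)$ a {\em scale} for $X$ if the following holds for a small fixed $c>0$. On each ball $B(p,2cr(p))$ the function $r$ is comparable to $r(p)$, and $X/r(p)$ is a graph with uniformly bounded derivatives. For a tensor $S$ we then set
\[
\nn{S}(p)=\sum_{i\le k}r(p)^i\sup|\nabla^iS|+r(p)^{k+\sigma}[\nabla^kS]_\sigma ,
\]
where the suprema and the H\"older seminorm are taken on $B(p,cr(p))$. These local norms are submultiplicative up to a constant. We write $a\lesssim b$ for $a\le Cb$ with a uniform constant $C$.

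Let $\nabla$ be the connection of $X$. Then
\[
H(X+D)=g_D^{ab}\langle\nabla_a\nabla_b(X+D),\nu_D\rangle,
\]
where the metric $g_D$ and the normal $\nu_D$ of $X+D$ are smooth functions of $dX+\nabla D$. Suppose that $\nn{\nabla D},\nn{\nabla D'}\lesssim1$, and that the maps on the segment from $X+D$ to $X+D'$ induce metrics uniformly equivalent to that of $X$. Put $a=\nn{A}+\nn{\nabla^2D}+\nn{\nabla^2D'}$. Differentiating the formula gives
\begin{align}
\nn{\Lc_{X+D}V}&\lesssim\nn{\nabla^2V}+a\nn{\nabla V},\label{eq:bound}\\
\nn{(\Lc_{X+D}-\Lc_{X+D'})V}&\lesssim\nn{\nabla(D-D')}\big(\nn{\nabla^2V}+a\nn{\nabla V}\big)+\nn{\nabla^2(D-D')}\nn{\nabla V}.\label{eq:compare}
\end{align}

We also need the following form of the interior Schauder estimates. Suppose that $\Delta u+bu=\psi$ for a fixed smooth metric and a fixed smooth function $b$, and that $r\lesssim1$. Applying the estimates on $B(p,2cr(p))$ to $u$ minus a Taylor polynomial gives
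\begin{equation}\label{eq:schauder}
\nn{\nabla u}\lesssim\|u\|_{C^1}+r\nn{\psi},\qquad \nn{\nabla^2u}\lesssim\|u\|_{C^2}+\nn{\psi},
\end{equation}
with the right-hand sides taken over the larger ball.

\subsection{The catenoid}
Write $(x,y)\in\R^n\times\R$. For $t\ge1$ set
\[
\gamma(t)=\int_t^\infty\frac{ds}{\sqrt{s^{2n-2}-1}}=\frac{t^{2-n}}{n-2}+O(t^{4-3n}),\qquad T=\gamma(1).
\]
The standard catenoid $\Cc$ is the union of the lower sheet $y=\gamma(|x|)$ and the upper sheet $y=2T-\gamma(|x|)$. They meet along the waist $|x|=1$. A {\em catenoid} is the image of $\Cc$ under a similarity. It lies between two parallel hyperplanes, and its Gauss map takes every value except the two directions of the axis.

Let $\nu$ point upward on the lower sheet. Fix a smooth function $\chi_+$ on $\Cc$ which is $0$ on the lower sheet and $1$ on the part $|x|\ge 3/2$ of the upper sheet. Let $C^{i,\sigma}_\mu$ be the space of functions on $\Cc$ whose local $C^{i,\sigma}$ norm at the scale $|x|$ is $O(|x|^\mu)$.

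\begin{lemma}\label{lem:cat}
Let $i\ge0$. There is a bounded linear map which assigns to each $\psi\in C^{i,\sigma}_{\sigma-n}$ a function $u\in C^{i+2,\sigma}_{2-n+\sigma}$ and a Killing field $\rho$ such that
\[
\Lc_\Cc(u\nu+\chi_+\rho)=\psi .
\]
The equation with $\psi=0$ also has a solution $(u_*,\rho_*)$ such that $u_*\in C^{i+2,\sigma}_{2-n}$ and, on the lower sheet, $u_*=\frac{n-1}{n-2}|x|^{2-n}+O(|x|^{4-3n})$, with the corresponding bounds on derivatives.
\end{lemma}

\begin{proof}
Since $2-n<2-n+\sigma<0$, the Laplacian $C^{i+2,\sigma}_{2-n+\sigma}\to C^{i,\sigma}_{\sigma-n}$ is an isomorphism; see \cite[\S9]{LP}. As $|A|^2=O(|x|^{-2n})$, the operator $L_\Cc$ is Fredholm of index zero between these spaces.

We find its kernel by expanding in spherical harmonics. Let $P$ be the position vector and $e_y$ the vertical unit vector. The radial Jacobi fields are spanned by $\langle e_y,\nu\rangle$ and $\langle P,\nu\rangle$. Their limits at the two ends are $(1,-1)$ and $(0,-2T)$, so no nontrivial combination decays. In degree one, the decaying solutions are $\langle a,\nu\rangle$ with $a\in\R^n$. Their radial factor has no zeros, so the maximum principle, applied to the quotient by this factor, excludes decaying solutions of higher degree. Thus the kernel is $\{\langle a,\nu\rangle:a\in\R^n\}$. By Green's formula and the index, the range is the $L^2$ annihilator of the kernel.

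For $b\in\R^n$ let $\rho_b(x,y)=(-yb,\langle b,x\rangle)$. The function $L_\Cc(\chi_+\langle\rho_b,\nu\rangle)$ has compact support. On the upper end, $\langle\rho_b,\nu\rangle$ and $\langle a,\nu\rangle$ are asymptotic, up to sign, to $\langle b,x\rangle$ and $\langle a,x\rangle|x|^{-n}$. Green's formula therefore shows that
\[
\int_\Cc\langle a,\nu\rangle L_\Cc(\chi_+\langle\rho_b,\nu\rangle)
\]
is a nonzero constant times $\langle a,b\rangle$. So these compactly supported functions span a complement of the range, which proves the first claim. For the second, take $\rho_*=2Te_y$ and $u_*=\langle P-\chi_+\rho_*,\nu\rangle$.
\end{proof}

\subsection{Jacobi fields with prescribed jets}\label{ss:jets}
Let $f\colon N\to\R^{n+1}$ be an immersion of a closed connected manifold which is minimal near a finite set $\Lambda$. Near each $p\in\Lambda$ use graph coordinates, in which $f$ is real analytic. The {\em Cauchy jet} of a function $u$ at $p$ is the list of derivatives $\partial^\alpha u(p)$ with $|\alpha|\le k$ and $\alpha_n\le1$. Suppose $u$ solves a linear homogeneous elliptic equation of second order with smooth coefficients. If its Cauchy jet vanishes, then so does its $k$-jet, as one sees by solving the equation for $\partial_n^2u$.

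Every nonempty open subset of $N\setminus\Lambda$ contains a small closed ball $\overline B$ with the following properties.
\begin{enumerate}[\rm (J1)]
\item The Dirichlet problem for $L_f$ on $N\setminus B$ is uniquely solvable.
\item Solutions of $L_fu=0$ on $N\setminus\overline B$ realize arbitrary Cauchy jets at the points of $\Lambda$.
\end{enumerate}
Indeed, by unique continuation the Dirichlet eigenvalues are strictly monotone in the radius of $B$, which gives (J1). The Cauchy--Kovalevskaya theorem realizes arbitrary Cauchy jets by solutions on small disjoint balls around the points of $\Lambda$. The complement of these balls in $N\setminus\overline B$ has no compact component. By the Lax--Malgrange theorem \cite{La,Ma}, these local solutions are therefore limits, in $C^\infty_{\rm loc}$, of solutions on $N\setminus\overline B$. The realizable jets form a dense linear subspace of a finite-dimensional space, and (J2) follows.

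\section{Interpolation: proof of Theorems \ref{th:interp} and \ref{th:runge}}\label{sec:interp}

Both theorems follow from the next result, which also locates the ends.

\begin{theorem}\label{th:glue}
Let $f\colon N\to\R^{n+1}$ be an immersion of a closed connected $n$-manifold. Assume that $f$ is minimal near a compact set $K$, and let $\Lambda\subset K$ be finite. For each $p\in N\setminus K$ let $Y_p$ be a catenoid through $o_p=f(p)$ whose tangent hyperplane there is that of $f$ at $p$. Assume that the $Y_p$ are all congruent and that the distance from $o_p$ to the waist of $Y_p$ is bounded.

Given $\epsilon>0$, there are points $p_1,\dots,p_J\in N\setminus K$ and a complete minimal immersion
\[
F\colon M=N\#Y_{p_1}\#\cdots\#Y_{p_J}=N_0\cup Y_1\cup\dots\cup Y_J\longrightarrow\R^{n+1}.
\]
Here $N_0\supset K$ is $N$ minus small balls around the $p_j$, and $Y_j$ is $Y_{p_j}$ minus a small ball around $o_{p_j}$. The following hold.
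\begin{enumerate}[\rm (i)]
\item $F$ has finite total curvature.
\item Near $K$ we have $F=f+u\nu$, where $\|u\|_{C^k}<\epsilon$ and the $k$-jet of $u$ vanishes on $\Lambda$.
\item $|F-f|<\epsilon$ on $N_0$, and $|F(w)-w|<\epsilon(1+|w-o_{p_j}|)$ for all $w\in Y_j$.
\end{enumerate}
\end{theorem}

\subsection{The initial hypersurface}
Write $H=H(f)$. Fix a smoothly bounded open set $U\subset N$ which contains the support of $H$ and satisfies $\overline U\cap K=\varnothing$. It is nonempty because $N$ is closed. Let $U_t$ be the $t$-neighborhood of $U$. We use a small parameter $h$ and put
\[
\delta=h^{n/(n-1)},\qquad \ell=h^{1/4}.
\]
Implicit constants never depend on $h$. Note that $\delta^{n-1}=h^n$.

Let $\{z_i\}$ be a maximal $30h$-separated subset of $\overline U$. Split $U$ into measurable sets $E_i\subset \overline B(z_i,30h)$. Put $p_{i,+}=z_i$ and choose $p_{i,-}$ at distance $10h$ from $z_i$. The points $p_j$, $j=(i,\pm)$, are $10h$-separated.

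For each $j$ use Euclidean coordinates $(x,y)$ with origin $f(p_j)$ and $y$-axis along $\pm\nu(p_j)$. There is a fixed $r_0>0$ such that $f$ and $Y_{p_j}$ are locally graphs $y=q_j(x)$ and $y=q_j'(x)$ over $|x|\le3r_0$. The functions $q_j,q_j'$ are $O(|x|^2)$ and have uniformly bounded derivatives.

Fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write $\chi_t=\chi(|x|/t)$. Let $\beta_j$ be the function on $N$ given by
\[
\beta_j=\tfrac1{n-2}\Delta_x\big(\chi_h|x|^{2-n}\big)\quad\text{on } h\le|x|\le2h,
\]
and by zero elsewhere. Then $|\beta_j|\lesssim h^{-n}$ and $\int_N\beta_j\to|\mathbb S^{n-1}|$ as $h\to0$. Define the neck sizes by
\begin{equation}\label{eq:sizes}
\delta_{i,\pm}^{\,n-1}\int_N\beta_{i,\pm}=C_0h^n\mp\frac12\int_{E_i}H ,
\end{equation}
where $C_0$ is so large that $\delta\le\delta_j\lesssim\delta$. Put $\gamma_j=\delta_j\gamma(|x|/\delta_j)$ and $\theta_j=1-\chi_{2\delta_j}$.

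Remove the ball $|x|<\delta_j$ from $N$ and from $Y_{p_j}$. Translate the latter by $2T\delta_je_y$, and replace the two graphs by
\[
y=\theta_jq_j+\chi_h\gamma_j\quad\text{(lower sheet)},\qquad
y=2T\delta_j+\theta_jq_j'-\chi_{r_0}\gamma_j\quad\text{(upper sheet)}.
\]
Over $|x|\le2\delta_j$ the two sheets form a piece of the catenoid $\Cc_j=\delta_j\Cc$. We obtain a smooth complete immersion $X\colon M\to\R^{n+1}$. Its sheets are identified with parts of $N$, $Y_{p_j}$, and $\Cc_j$ through the coordinate $x$. We orient $\Cc_j$ and $Y_{p_j}$ compatibly with $M$.

Let $r=\delta+\dist(\cdot,\{p_j\}_j)$ on $N$ and $r=\delta+\dist(\cdot,o_{p_j})$ on $Y_{p_j}$. This gives a scale for $X$, comparable to $|x|$ near the necks. Define the weight
\[
\omega=(1+r)^{\sigma-n}+\delta^{-1}(\delta/r)^{n-\sigma}.
\]
Then $\nn{A_X}\lesssim\omega$, and $\omega\gtrsim1$ where $r\lesssim1$. From $\delta^{n-1}=h^n$ we also get
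\begin{equation}\label{eq:weight}
\begin{aligned}
(\delta/r)^{n-1}&\lesssim h\omega&&\text{if } r\lesssim1,\\
\omega&\lesssim\delta^{-1}(\delta/r)^{n-\sigma}&&\text{if } r\lesssim h,\\
\omega&\lesssim h^{-\sigma}(1+r)^{\sigma-n}&&\text{if } r\gtrsim h.
\end{aligned}
\end{equation}
For functions $\phi$ and maps $V\colon M\to\R^{n+1}$ we use the Banach norms
\[
\|\phi\|=\sup_M\frac{\nn{\phi}}\omega,\qquad
\|V\|=\sup_{N_0}|V|+\sup_M\nn{\nabla V}+\sup_M\frac{\nn{\nabla^2V}}\omega .
\]
Computing $\nabla^2V$ with the metric of $f$, $Y_{p_j}$, or $\Cc_j$ instead of that of $X$ changes it by $O(\omega\nn{\nabla V})$ in the regions where we do so. This does not affect any of the estimates.

A function on $N$ is regarded as a function on $M$ by multiplying it by $\theta_j$ near each $p_j$ and extending by zero. A map $W\colon N\to\R^{n+1}$ is transferred to $M$ in a different way. Let $\Ec W$ equal $W$ away from the necks, $W(p_j)+\theta_j(W-W(p_j))$ on the $j$-th lower sheet, and the constant $W(p_j)$ on $Y_j$. If $\nn{\nabla W}\le\lambda_1$ and $\nn{\nabla^2W}\le\lambda_2$, then
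\begin{equation}\label{eq:ext}
\nn{\nabla\Ec W}\lesssim\lambda_1,\qquad\nn{\nabla^2\Ec W}\lesssim\lambda_2+\lambda_1\omega .
\end{equation}

\subsection{Cancelling the mean curvature}
Suppose that $\psi_i$ are uniformly bounded functions with zero integral, supported in $\overline B(z_i,30h)$. These balls have bounded overlap, so the Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\Big|\int_N\xi\sum_i\psi_i\Big|\lesssim h\|\xi\|_{W^{1,1}(N)}\qquad\text{for all }\xi.
\end{equation}

\begin{lemma}\label{lem:H}
The function $g_0=H+\sum_{i,\pm}\pm\delta_{i,\pm}^{n-1}\beta_{i,\pm}$ on $N$ satisfies
\[
\|H(X)-g_0\|\lesssim h,\qquad\Big|\int_Ng_0\xi\Big|\lesssim h\|\xi\|_{W^{1,1}}.
\]
\end{lemma}

\begin{proof}
The second bound follows from \eqref{eq:sizes} and \eqref{eq:poincare}.

For the first, write the mean curvature of a graph as $\mathcal M(v)=a^{lm}(\nabla v)\partial_l\partial_mv$, and recall that $\mathcal M(\gamma_j)=0$. On $|x|\le4\delta_j$ we have $\nn{H(X)}+\nn{g_0}\lesssim1\lesssim\delta\omega$. On the lower sheet over $4\delta_j\le|x|\le h$,
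\[
\nn{\mathcal M(q_j+\gamma_j)-\mathcal M(q_j)}\lesssim\nn{\nabla\gamma_j}\nn{\nabla^2q_j}+\nn{\nabla q_j}\nn{\nabla^2\gamma_j}\lesssim(\delta/r)^{n-1}\lesssim h\omega .
\]
Over $h\le|x|\le2h$ the gradients of $q_j$ and $\chi_h\gamma_j$ are $O(h)$ and their Hessians are $O(1)$. Hence
\[
\mathcal M(q_j+\chi_h\gamma_j)=\mathcal M(q_j)+\Delta_x(\chi_h\gamma_j)+O(h)=\mathcal M(q_j)+\delta_j^{n-1}\beta_j+O(h)
\]
in the local norms. The sign in $g_0$ accounts for the direction of the $y$-axis. On the upper sheet $\mathcal M(q_j')=0$. The same computation applies there, and the cutoff $\chi_{r_0}$ contributes $O(\delta^{n-1})$. Elsewhere $H(X)=g_0$.
\end{proof}

Thus $H(X)$ is not small pointwise, but it is small on average. The next lemma removes errors of this kind.

\begin{lemma}\label{lem:osc}
Let $h\le t\le\ell$. Let $g$ be a function on $N$, supported in $U_{50t}$, such that
\[
\nn{g}\lesssim1,\qquad\|g\|_{C^\sigma(N)}\lesssim h^{-\sigma},\qquad\Big|\int_Ng\xi\Big|\lesssim t\|\xi\|_{W^{1,1}}\quad\text{for all }\xi.
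\]
There is a map $V=\Ec W$, depending linearly on $g$ and vanishing on $N\setminus U_{t^{1/4}}$, with
\begin{equation}\label{eq:osc}
|V|+\nn{\nabla V}\lesssim h^{-\sigma}t^{1/2},\qquad\nn{\nabla^2V}\lesssim h^{-\sigma}(1+t^{1/2}\omega).
\end{equation}
Moreover, $\|\Lc_{X+D}V-g\|\lesssim h^{-2\sigma}t^{1/4}$ whenever $\nn{\nabla D}\lesssim h^{1/2-\sigma}$ and $\nn{\nabla^2D}\lesssim h^{-\sigma}\omega$.
\end{lemma}

\begin{proof}
Solve $\Delta u-u=g$ on $N$. The Green function of this operator is bounded in $W^{1,1}$, uniformly in its pole, so $|u|\lesssim t$. The global Schauder estimate gives $\|u\|_{C^{2,\sigma}}\lesssim h^{-\sigma}$. By interpolation, $|\nabla u|\lesssim h^{-\sigma}t^{1/2}$. Since $r\lesssim t$ on the support of $g$, \eqref{eq:schauder} yields
\[
\nn{\nabla u}\lesssim h^{-\sigma}t^{1/2},\qquad\nn{\nabla^2u}\lesssim h^{-\sigma},\qquad\nn{u}\lesssim t+rh^{-\sigma}t^{1/2}.
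\]
Let $\zeta$ be a standard cutoff equal to $1$ on $U_{t^{1/4}/2}$ and to $0$ outside $U_{t^{1/4}}$. Where $\zeta$ is not locally constant, $r$ is comparable to $t^{1/4}$. So $\zeta u$ satisfies the same three bounds, and
\[
\nn{L_f(\zeta u)-g}\lesssim h^{-\sigma}t^{1/4}.
\]
Put $W=\zeta u\nu$. Then \eqref{eq:osc} follows from \eqref{eq:ext}.

It remains to estimate $\Lc_{X+D}V-g$. It vanishes on each $Y_j$, where $V$ is constant. On $|x|\le4\delta_j$ we have $\omega\gtrsim\delta^{-1}$, so by \eqref{eq:bound} both terms are $O(h^{-2\sigma}t^{1/2}\omega)$. On the rest of $N_0$ we have $V=W$ and $\Lc_fW=L_f(\zeta u)$. There $X+D=f+D'$ with
\[
\nn{\nabla D'}\lesssim h^{1/2-\sigma}+(\delta/r)^{n-1},\qquad\nn{\nabla^2D'}\lesssim h^{-\sigma}\omega .
\]
By \eqref{eq:compare} and \eqref{eq:weight}, $\nn{\Lc_{X+D}W-\Lc_fW}\lesssim h^{-2\sigma}t^{1/2}\omega$.
\end{proof}

Apply Lemma \ref{lem:osc} with $g=-g_0$ and $t=h$. Call the resulting map $V_0$, and set
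\[
X_0=X+V_0 .
\]
Then $X_0=f$ on $N\setminus U_\ell$. Also, $V_0$ equals a constant $v_j$ on $Y_j$ and on the $j$-th neck $|x|\le2\delta_j$. Since $H(X_0)=H(X)+\int_0^1\Lc_{X+sV_0}V_0\,ds$, the two lemmas give
\begin{equation}\label{eq:error}
\|H(X_0)\|\lesssim h^{1/4-2\sigma}.
\end{equation}

\subsection{The linearized equation}
Write $\Lc=\Lc_{X_0}$. By \eqref{eq:bound} and \eqref{eq:osc}, $\|\Lc V\|\lesssim h^{-\sigma}\|V\|$. The point of the next lemma is that the necks absorb the local averages of an error by changing their sizes. No nondegeneracy assumption on $f$ is needed.

\begin{lemma}\label{lem:inverse}
For small $h$, the operator $\Lc$ has a right inverse $\Rc$ with $\|\Rc\|\lesssim h^{-6\sigma}$. On $N\setminus U_{h^{1/16}}$, every $\Rc\phi$ has the form $u\nu$, where the Cauchy jets of $u$ vanish on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\|\phi\|\le1$. We construct maps $V_1,\dots,V_5$, each depending linearly on $\phi$.

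\smallskip
{\em Step 1: the region without necks.}
Fix a ball $\overline B\subset U$ as in \S\ref{ss:jets}. Let $\zeta$ be a standard cutoff on $N$ equal to $0$ on $U_{\ell/2}$ and to $1$ outside $U_\ell$. By \eqref{eq:weight}, $\nn{\zeta\phi}\lesssim h^{-\sigma}$ and $\|\zeta\phi\|_{C^\sigma(N)}\lesssim h^{-2\sigma}$. Solve $L_fu=\zeta\phi$ on $N\setminus B$ with zero boundary values. Near $\Lambda$ the scale $r$ is comparable to $1$, so the Cauchy jets of $u$ are $O(h^{-2\sigma})$. Remove them by subtracting a combination of finitely many fixed Jacobi fields given by (J2).

Fix a cutoff $\zeta'$ which vanishes near $\overline B$ and equals $1$ near $N\setminus U$. Put $V_1=\Ec(\zeta'u\nu)$. By \eqref{eq:schauder} and \eqref{eq:ext}, $\|V_1\|\lesssim h^{-2\sigma}$. The remainder $\phi_1=\phi-\Lc V_1$ satisfies $\|\phi_1\|\lesssim h^{-3\sigma}$, and it vanishes on $N\setminus U_\ell$.

\smallskip
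{\em Step 2: the necks.}
Consider a pair $(u,\rho)$ on $\Cc_j$ which is obtained by dilation from a pair of norm at most $1$ in Lemma \ref{lem:cat}, with $i=k$. Thus $\nn{u}\lesssim\delta(\delta/r)^{n-2-\sigma}$, $|\nabla\rho|\lesssim1$, and $|\rho(0)|\lesssim\delta$. Assume that $\psi=\Lc_{\Cc_j}(u\nu+\chi_+\rho)$ is supported in $|x|\le h$. Extend $\chi_+$ by $1$ over the rest of $Y_j$ and by $0$ over the rest of $M$, and define
\[
\Tc_j(u,\rho)=\chi_hu\,\nu_{\Cc_j}+\chi_+\,\rho\circ(X_0-v_j).
\]
This map has norm $\lesssim1$. The supports for different $j$ are disjoint. We claim that
\begin{equation}\label{eq:neck}
\big\|\Lc\Tc_j(u,\rho)-\psi-[L_{\Cc_j},\chi_h]u\big\|\lesssim h^{1/2-\sigma}.
\end{equation}

On $|x|\le2\delta_j$ we have $X_0-v_j=\Cc_j$, so there is no error. Outside this set $\chi_+$ is locally constant, and the Killing term is annihilated both by $\Lc$ and by $\Lc_{\Cc_j}$. On $|x|\le2h$ we have $X_0=\Cc_j+D$, where, by \eqref{eq:osc},
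\[
\nn{\nabla D}\lesssim h^{1/2-\sigma},\qquad\nn{\nabla^2D}\lesssim h^{-\sigma}+h^{1/2-\sigma}\omega .
\]
The field $\chi_hu\nu_{\Cc_j}$ has Hessian $O(\omega)$. Its gradient is $O((\delta/r)^{n-1-\sigma})$, which is both $O(1)$ and $O(h\omega)$. So \eqref{eq:neck} follows from \eqref{eq:compare}. The commutator in \eqref{eq:neck} has norm $\lesssim1$ and is supported in the two annuli $h\le|x|\le2h$.

By \eqref{eq:weight} we may apply Lemma \ref{lem:cat}, after dilation, to $\psi=\chi_{h/2}\phi_1$ on each $\Cc_j$. Let $V_2$ be the sum of the resulting maps $\Tc_j(u,\rho)$. Then $\|V_2\|\lesssim h^{-3\sigma}$, and
\[
\|\phi_1-\Lc V_2-\phi_2\|\lesssim h^{1/2-4\sigma}
\]
for a function $\phi_2$ with $\|\phi_2\|\lesssim h^{-3\sigma}$. This function vanishes on every set $|x|\le h/2$ and on $N\setminus U_\ell$. In particular, $\nn{\phi_2}\lesssim h^{-4\sigma}$ on $N_0$.

\smallskip
{\em Step 3: changing the neck sizes.}
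For $j=(i,+)$, dilate the homogeneous solution $(u_*,\rho_*)$ of Lemma \ref{lem:cat} to $\Cc_j$. Let $b_i$ be the corresponding commutator in \eqref{eq:neck}. Then $\nn{b_i}\lesssim1$. On the lower sheet, the expansion of $u_*$ gives
\[
b_i=(n-1)\delta_j^{n-1}\beta_j+o(1).
\]
Hence $\int_{N_0}b_i$ is comparable to $h^n$. Choose $\lambda_i$ so that $\lambda_i\int_{N_0}b_i=\int_{E_i}\phi_2$; then $|\lambda_i|\lesssim h^{-4\sigma}$. Put
\[
V_3=\sum_i\lambda_i\Tc_{i,+}(u_*,\rho_*),\qquad\phi_3=\phi_2-\sum_i\lambda_ib_i .
\]
We have $\|V_3\|+\|\phi_3\|\lesssim h^{-4\sigma}$ and $\|\phi_2-\Lc V_3-\phi_3\|\lesssim h^{1/2-5\sigma}$.

\smallskip
{\em Step 4: the remainder on $N$.}
Let $g$ be the restriction of $\phi_3$ to $N_0$, regarded as a function on $N$. It is supported where $r\gtrsim h$ and in $\overline{U_\ell}$, and $\nn{g}\lesssim h^{-4\sigma}$. By the choice of $\lambda_i$, it is a sum of functions with zero integral as in \eqref{eq:poincare}, plus a function supported in the layer $\overline{U_\ell}\setminus U$. The trace inequality gives $\int_{U_\ell\setminus U}|\xi|\lesssim\ell\|\xi\|_{W^{1,1}}$. So $h^{4\sigma}g$ satisfies the hypotheses of Lemma \ref{lem:osc} with $t=\ell$. Taking $D=V_0$ there, we obtain $V_4$ with
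\[
\|V_4\|\lesssim h^{-5\sigma},\qquad\|\Lc V_4-g\|\lesssim h^{1/16-6\sigma}.
\]

\smallskip
{\em Step 5: the remainder on $Y_j$.}
Let $\psi_j$ be the restriction of $\phi_3$ to $Y_j$, regarded as a function on $Y=Y_{p_j}$. It is supported where $r\gtrsim h$. By \eqref{eq:weight}, its norm in $C^{0,\sigma}_{\sigma-n}(Y)$ is $\lesssim h^{-6\sigma}$. Lemma \ref{lem:cat} with $i=0$ gives a map $W$ with $\Lc_YW=\psi_j$.

Subtract a Killing field from $W$ so that $\langle W,\nu\rangle$ has zero $1$-jet at $o_{p_j}$. Then subtract the tangential part of $W$, multiplied by a fixed cutoff equal to $1$ near $o_{p_j}$. Neither operation changes $\Lc_YW$. By \eqref{eq:schauder} and the interior estimates on the ends,
\[
\nn{\nabla^2W}\lesssim h^{-6\sigma}(1+r)^{\sigma-n},\qquad\nn{\nabla W}\lesssim h^{-6\sigma}\min\{r,1\},\qquad |W|\lesssim h^{-6\sigma}r^2 .
\]

Let $V_5=\theta_jW$ on each $Y_j$ and $V_5=0$ on $N_0$. Then $\|V_5\|\lesssim h^{-6\sigma}$. On $|x|\le4\delta_j$ we have $\psi_j=0$ and $\nn{\Lc V_5}\lesssim h^{-6\sigma}\lesssim h^{-6\sigma}\delta\omega$. On the rest of $Y_j$, the immersion $X_0$ is a translate of $Y+D$ with $D=-\chi_{r_0}\gamma_je_y$. Here $\nn{\nabla D}+r\nn{\nabla^2D}\lesssim(\delta/r)^{n-1}$. So \eqref{eq:compare} and \eqref{eq:weight} give
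\[
\Big\|\Lc V_5-\sum_j\psi_j\Big\|\lesssim h^{1-6\sigma}.
\]

\smallskip
Put $\Rc_0\phi=V_1+\dots+V_5$. We have shown that
\[
\|\Rc_0\|\lesssim h^{-6\sigma},\qquad\|\Lc\Rc_0-{\rm Id}\|\lesssim h^{1/16-6\sigma}.
\]
For small $h$, the operator $\Rc=\Rc_0(\Lc\Rc_0)^{-1}$ is therefore a right inverse with the stated bound. The last assertion holds because $V_2,\dots,V_5$ vanish on $N\setminus U_{h^{1/16}}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:glue}}
Let $Q(V)=H(X_0+V)-H(X_0)-\Lc V$. For small $\|V\|$ and $\|V'\|$, \eqref{eq:compare} gives
\[
\|Q(V)-Q(V')\|\lesssim h^{-\sigma}(\|V\|+\|V'\|)\|V-V'\|.
\]
By \eqref{eq:error} and Lemma \ref{lem:inverse}, the map
\[
V\longmapsto-\Rc\big(H(X_0)+Q(V)\big)
\]
is, for small $h$, a contraction of the ball $\|V\|\le h^{1/5}$ into itself. Indeed, its value at $0$ has norm $\lesssim h^{1/4-8\sigma}$, and its Lipschitz constant is $\lesssim h^{1/5-7\sigma}$. Let $V$ be the fixed point and put $F=X_0+V$. Then $H(F)=0$.

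Since $|\nabla(F-X)|\lesssim h^{1/5}$, the map $F$ is a complete immersion. On each end $|A_F|=O(r^{\sigma-n})$, which gives (i). The same gradient bound, together with $|F-X|\lesssim h^{1/5}$ on $N_0$, gives (iii) for small $h$.

On a fixed neighborhood of $K$ we have $F=f+u\nu$ with $\|u\|_{C^k}\lesssim h^{1/5}$, and the Cauchy jets of $u$ vanish on $\Lambda$. Both $f$ and $F$ are minimal there. Hence $u$ is smooth and solves a linear homogeneous elliptic equation, and (ii) follows from \S\ref{ss:jets}.

Finally, $F$ is of class $C^{k+2,\sigma}$, and its local images are real analytic. It becomes smooth after composing with a diffeomorphism of $M$ which is close to the identity and equal to it near $K$. \qed

\subsection{Proof of Theorems \ref{th:interp} and \ref{th:runge}}\label{ss:close}
We use two elementary operations, here and in Section \ref{sec:CY}.

{\em Closing up.} Let $f\colon K\to\R^{n+1}$ be a compact minimal hypersurface with boundary, and let $K^+$ be a slight extension of $K$. For small $\eta$, the map $(p,t)\mapsto f(p)+t\nu(p)$ is an immersion of $K^+\times[0,\eta]$. Restricting it to the boundary, with corners rounded, gives a closed hypersurface. This hypersurface contains a neighborhood of $K$ in $K^+$ and lies as close to $f(K)$ as we wish.

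{\em Tubes.} Two immersed hypersurfaces can be joined by a thin immersed tube along an arc, compatibly with their orientations. In particular, we can attach a small sphere having a flat spot at any prescribed point. This does not change the diffeomorphism type.

To prove Theorem \ref{th:runge}, close up $K$ and join the components by tubes attached away from $K$. Then apply Theorem \ref{th:glue}, with each $Y_p$ a unit catenoid tangent to $f$ at a point of its waist.

For Theorem \ref{th:interp}, Hirsch's theorem \cite{Hi} provides an immersion $N\to\R^{n+1}$. Attach small spheres with flat spots at the prescribed values and compose with a diffeomorphism of $N$. We obtain an immersion which extends the given map and is flat near $\Lambda$. Apply Theorem \ref{th:glue} with $K=\Lambda$. A catenoid is a twice punctured sphere, so $M$ is diffeomorphic to $N$ minus $2J$ points, by a diffeomorphism equal to the identity near $\Lambda$. \qed

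\section{Complete hypersurfaces in convex domains: proof of Theorem \ref{th:CY}}\label{sec:CY}

Let $\Omega$ be a bounded convex domain with smooth boundary. Let $\tau$ be the signed distance to $\partial\Omega$, negative inside, and put $\Omega_t=\{\tau<t\}$. The function $\tau$ is convex, and it is smooth outside $\Omega_{-t_0}$ for some $t_0>0$. There is $R>0$ such that each point of $\partial\Omega$ lies on a ball of radius $R$ contained in $\overline\Omega$. The same $R$ works for every $\Omega_t$ with $t\ge0$.

A {\em piece in $\Omega$} is a minimal immersion $f\colon K\to\overline\Omega$ of a compact connected $n$-manifold such that $f(\partial K)\subset\partial\Omega$.

\begin{lemma}\label{lem:step}
Let $\Omega\Subset\Omega'$ be bounded convex domains with smooth boundary, and let $f\colon K\to\overline\Omega$ be a piece in $\Omega$. Let $\Lambda\subset K$ and $Z'\subset\Omega'\setminus\overline\Omega$ be finite sets, and let $\epsilon>0$. There are $s\in(0,\epsilon)$ and a piece $F\colon K'\to\overline{\Omega'_s}$ in $\Omega'_s$, with $K$ contained in the interior of $K'$, such that the following hold.
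\begin{enumerate}[\rm (a)]
\item $\|F-f\|_{C^k(K)}<\epsilon$, $F=f$ on $\Lambda$, and $Z'\subset F(K')$.
\item $F(K'\setminus K)\cap\Omega_{-\epsilon}=\varnothing$.
\item If $Z'=\varnothing$ and $\Omega'=\Omega_t$, then every path in $K'$ from $K$ to $\partial K'$ has length greater than $\sqrt{Rt}$ in the metric of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Below, $O(\eta)$ refers to constants depending only on $\Omega'$.

Close up $K$ as in \S\ref{ss:close}. This gives a closed connected hypersurface in $\Omega_\eta$, made of a slight extension of $K$, a rim lying in $\{|\tau|<\eta\}$, and a parallel copy of $K$. We move the parallel copy out to $\partial\Omega$. Choose $x_0\in\Omega_{-2\eta}$ off the hypersurface. There is a diffeomorphism of $\R^{n+1}\setminus\{x_0\}$ which preserves the rays from $x_0$, is the identity outside $\Omega_{-\eta}$, and sends the parallel copy into $\{\tau>-2\eta\}$. Apply it to the parallel copy only. We get a closed immersion $f\colon N\to\Omega'$ extending the given one, with
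\[
|\tau\circ f|<2\eta\quad\text{on }N\setminus K .
\]
If $Z'\neq\varnothing$, attach small spheres with flat spots at the points of $Z'$, using tubes in $\Omega'\cap\{\tau>-2\eta\}$ which start away from $K$. Let $\Lambda'\subset N$ consist of the points of these flat spots which lie over $Z'$. In all cases $\tau\circ f>-2\eta$ on $N\setminus K$.

For $p\in N\setminus K$ put $e(p)=\nabla\tau(f(p))$, and let $\Pi_p$ be the hyperplane through $f(p)$ orthogonal to $e(p)$. By convexity,
\begin{equation}\label{eq:support}
\tau>-2\eta\quad\text{on }\Pi_p .
\end{equation}
Choose a direction which makes an angle at most $\eta$ with $e(p)$, and an angle at least $\eta/2$ with both $\pm\nu(p)$. There is a catenoid $Y_p$ with axis in this direction which is tangent to $f$ at $p$. We take all the $Y_p$ congruent, and so small that each lies between two parallel hyperplanes at distance $\eta$. The lower bound on the angle keeps the points of tangency at bounded distance from the waists. Moreover,
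\[
\dist(w,\Pi_p)\le\eta(1+|w-f(p)|)\qquad\text{for all }w\in Y_p .
\]

Apply Theorem \ref{th:glue} with the compact set $K\cup\Lambda'$, the interpolation set $\Lambda\cup\Lambda'$, and a tolerance less than $\min\{\eta,\epsilon,\dist(f(N),\partial\Omega')\}$. By (iii), the resulting map $F$ is proper and $F(N_0)\subset\Omega'$. Also by (iii),
\begin{equation}\label{eq:flat}
\dist(F(w),\Pi_{p_j})=O(\eta)\qquad\text{if }w\in Y_j\text{ and }F(w)\in\overline{\Omega'_1}.
\end{equation}
By Sard's theorem there is $s\in(0,\min\{\epsilon,1\})$ such that $F$ is transverse to $\partial\Omega'_s$. Let $K'$ be the component of $F^{-1}(\overline{\Omega'_s})$ which contains $N_0$. Then $F|_{K'}$ is a piece in $\Omega'_s$, and (a) holds. For small $\eta$, (b) follows from (iii) on $N_0\setminus K$, and from \eqref{eq:support} and \eqref{eq:flat} on the $Y_j$.

We prove (c). The boundary $\partial K'$ lies in $\bigcup_jY_j$. So a path from $K$ to $\partial K'$ ends in some $Y_j$, and it has to cross the $j$-th neck $\partial Y_j$. Let $x\in\partial\Omega$ be the point nearest to $f(p_j)$. The image of that neck is within $O(\eta)$ of $x$. The hyperplane $\Pi_{p_j}$ is parallel to the tangent hyperplane $\Pi$ of $\partial\Omega$ at $x$, and at distance at most $2\eta$ from it. By \eqref{eq:flat}, the image of the endpoint is within $O(\eta)$ of $\Pi$. It also lies outside $\Omega_t$.

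Now $\Omega_t$ contains the open ball of radius $R+t$ concentric with the inner ball of radius $R$ at $x$. This ball meets $\Pi$ in the disc of radius $\sqrt{2Rt+t^2}$ centered at $x$. So the path has length at least $\sqrt{2Rt}-o(1)$ as $\eta\to0$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CY}]
Let a compact minimal hypersurface in $\Dc$ be given; if there is none to approximate, take a flat disc. Choose a smoothly bounded convex domain $\Omega\Subset\Dc$ which contains it and satisfies $\partial\Omega\cap Z=\varnothing$. Using \S\ref{ss:close}, extend the hypersurface to a closed connected one in $\Omega$ with flat spots at the finitely many points of $Z\cap\Omega$. Apply Theorem \ref{th:glue} and cut along $\partial\Omega_s$, for a small regular value $s$, as in the preceding proof. We get a piece $f_1\colon K_1\to\overline{\Omega^1}$ in $\Omega^1=\Omega_s$ which approximates the given hypersurface.

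We now use Lemma \ref{lem:step} repeatedly to construct pieces $f_i\colon K_i\to\overline{\Omega^i}$ in convex domains $\Omega^1\Subset\Omega^2\Subset\cdots\Subset\Dc$. They will satisfy
\[
\partial\Omega^i\cap Z=\varnothing,\qquad Z\cap\Omega^i\subset f_i(K_i).
\]
At each application, $\Lambda$ contains a chosen preimage of every point of $Z$ reached so far, and $s$ is so small that no further point of $Z$ lies in $\overline{\Omega'_s}\setminus\Omega'$. We alternate two moves.

{\em Enlarging.} Apply the lemma once. Take $\Omega'\Subset\Dc$ containing the next set of a fixed compact exhaustion of $\Dc$, with $\partial\Omega'\cap Z=\varnothing$, and take $Z'=Z\cap(\Omega'\setminus\overline{\Omega^i})$.

{\em Lengthening.} Let $\Omega=\Omega^i$, with inner radius $R$ as above. Choose $t>0$ such that $\overline{\Omega_{2t}}$ lies in $\Dc$ and contains no new point of $Z$. Choose $m\in\mathbb N$ with $mRt>4$. Apply the lemma $m$ times with $Z'=\varnothing$, each time passing to the parallel domain at distance $t/m$ and taking $s<t/m$. The lower bounds in (c) add up to $m\sqrt{Rt/m}>2$.

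At the $i$-th application we use $C^{k+i}$ approximation with a tolerance $\epsilon_i<2^{-i}$. If the $\epsilon_i$ decrease fast enough, the $f_i$ converge smoothly on compact sets to a minimal immersion
\[
F\colon M=\bigcup_iK_i\longrightarrow\Dc
\]
with the following properties. It approximates the given hypersurface. On $K_i$ we have $|F-f_i|<2^{1-i}$, and $F$-lengths of curves are at least half of their $f_i$-lengths.

The $\Omega^i$ exhaust $\Dc$, so $Z\subset F(M)$. A divergent path in $M$ crosses the layer $K_{i+1}\setminus K_i$, from $K_i$ to $\partial K_{i+1}$, for all large $i$. It therefore gains length more than $1$ from each of infinitely many lengthening moves, and $F$ is complete. Finally, (b) shows that $F(K_{i+1}\setminus K_i)$ is disjoint from $(\Omega^i)_{-2^{1-i}}$. These domains also exhaust $\Dc$, so $F\colon M\to\Dc$ is proper.
\end{proof}

\end{document}
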